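\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{\bf A Liouville theorem for steady planar Euler flows with vorticity of one sign, and related exterior problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the steady Euler flows in the plane whose vorticity has one sign and whose speed stays between two positive constants near infinity: they are either parallel or circular. Nothing is assumed about stagnation points in the finite part of the plane, and none of the three hypotheses can be dropped. The main step is that a bounded flow with vorticity of one sign is circular as soon as its streamlines are closed near infinity. The total vorticity may be infinite, and no decay or asymptotic symmetry is required. For bounded flows with closed streamlines and with vorticity of one sign near infinity, we also solve the exterior Serrin problem, and we show that a flow around a disk is circular if and only if it exerts no force on the disk. The proofs take the pressure and the direction of the flow as independent variables. Each isobar then carries a closed convex curve, whose isoperimetric deficit is a convex function of the pressure. A monotonicity formula shows that this deficit cannot increase in a bounded flow.
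\end{abstract}

\tableofcontents

\section{Introduction and main results}

We write $B_r$ for the open disk of radius $r$ centered at the origin, $C_r=\partial B_r$, $e_r=x/|x|$, $(x_1,x_2)^\perp=(-x_2,x_1)$ and $\T=\R/2\pi\mathbb Z$. Integrals over curves are taken with respect to arc length. By a \emph{flow} we mean a $C^2$ solution $v$ of the steady Euler equations
\begin{equation}\label{euler}
v\cdot\nabla v+\nabla p=0,\qquad \dv v=0.
\end{equation}
Its vorticity is $\omega=\partial_1v_2-\partial_2v_1$, and its stagnation points are the zeros of $v$. All the flows below have a stream function $u$, so that $v=\nabla^\perp u$ and $\omega=\Delta u$. A flow is \emph{parallel} if $v\cdot e\equiv0$ for some unit vector $e$, and \emph{circular} if $v(x)\cdot(x-x_0)\equiv0$ for some point $x_0$. A function \emph{has one sign} on a set if it is nonnegative on that set or nonpositive on that set.

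\subsection{Liouville-type results in the plane}

Hamel and Nadirashvili proved in \cite{hn1} that a flow in $\R^2$ with $0<\inf|v|\le\sup|v|<\infty$ is parallel. Their circular counterparts of this result \cite{hn2}, in the punctured plane and outside a disk, need one more assumption:
\begin{equation}\label{decay}
v\cdot e_r=o(1/|x|)\quad\hbox{as }|x|\to\infty.
\end{equation}
It makes the distant streamlines converge to circles, so that moving planes can be started from infinity. In other words, symmetry is assumed at infinity and then propagated inward.

Other symmetry results in the plane rely on integrability. G\'omez-Serrano, Park, Shi and Yao \cite{gpsy} showed that a smooth, compactly supported, nonnegative steady vorticity is radial, the velocity being given by the Biot--Savart law. Fan, Wang, Xie and Zhan \cite{fwxz} recently extended this to $\omega\in C^1\cap L^1\cap L^\infty$. There the far field is, to leading order, that of a point vortex. Flows with compact support or finite energy are treated in \cite{r,der} under assumptions on the stagnation set.

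Our aim is to obtain circular symmetry with no information on the shape of the far field.

\begin{theo}\label{th1}
Let $v$ be a flow in $\R^2$ whose vorticity has one sign, and assume that
\begin{equation}\label{pinch}
0<\liminf_{|x|\to\infty}|v(x)|\le\limsup_{|x|\to\infty}|v(x)|<\infty.
\end{equation}
Then $v$ is either parallel or circular.
\end{theo}

Each hypothesis is needed. The elliptical flow $u=x_1^2+2x_2^2$ violates only the upper bound in \eqref{pinch}. The Stuart vortices $u=\ln(\sqrt2\cosh x_2+\cos x_1)$, for which $\omega=e^{-2u}$, violate only the lower bound. To violate only the sign condition, take a circular flow centered at $0$ which vanishes in $B_1$ and has speed $1$ near infinity, and add a circular flow with another center and with compact support in $B_1$.

The circular alternative comes from a result with no lower bound on the speed. We say that $v$ has \emph{closed streamlines at infinity} if there is a closed streamline $\gamma$ outside of which $v$ is defined, does not vanish, and has only closed streamlines. This is a purely topological condition. The streamlines could a priori be very elongated, far from convex, or wound in spirals.

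\begin{theo}\label{th2}
Let $v$ be a bounded flow in $\R^2$ whose vorticity has one sign. If $v$ has closed streamlines at infinity, then $v$ is circular.
\end{theo}

This is new when $\omega$ is not integrable, as for $u=(1+|x|^2)^{\kappa/2}$ with $0<\kappa\le1$. In that range the equation near infinity does not make the streamlines round. Indeed, for $0<\varepsilon<1$, the homogeneous solution (see \cite{ls})
\begin{equation}\label{kepler}
u=\sqrt{|x|+\varepsilon x_1},\qquad\omega=\frac{1-\varepsilon^2}{4u^3},
\end{equation}
has positive vorticity and is at rest at infinity, yet its streamlines are homothetic ellipses. It exerts a force on the origin. The proof of Theorem~\ref{th2} therefore has to use that a flow in the whole plane exerts no force.

When the stagnation set is connected, the sign condition is only needed at infinity. We use the following assumption in the next three theorems:
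\begin{equation}\label{V}
\begin{array}{c}
\hbox{$v$ is bounded, $v$ has closed streamlines at infinity,}\\
\hbox{and $\omega$ has one sign outside some disk.}
\end{array}
\end{equation}

\begin{theo}\label{th3}
Let $v$ be a flow in $\R^2$ satisfying \eqref{V}. If its set of stagnation points is connected, then $v$ is circular.
\end{theo}

\subsection{Flows around a disk and a Serrin-type free boundary problem}

Outside a disk, condition \eqref{decay} can be replaced by the vanishing of the force.

\begin{theo}\label{th4}
Let $v\in C^2(\R^2\setminus B_a)$ be a flow satisfying \eqref{V}, with $|v|>0$ in $\R^2\setminus B_a$ and $v\cdot e_r=0$ on $C_a$. Then $v$ is circular if and only if
$$\int_{C_a}p\,e_r=0.$$
\end{theo}

\begin{theo}\label{th5}
Let $\Omega$ be the exterior of a $C^2$ Jordan curve, and let $v\in C^2(\overline\Omega)$ be a flow satisfying \eqref{V}, with $|v|>0$ in $\Omega$. Assume that $v$ is tangent to $\partial\Omega$ and that $|v|$ is constant, possibly zero, on $\partial\Omega$. Then $\partial\Omega$ is a circle and $v$ is circular.
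\end{theo}

In both statements the streamlines are automatically closed if $\inf|v|>0$, by \cite[Lemma~2.6]{hn2}. The exterior free boundary problem was solved by Cao, Fan and Zhan \cite{cfz} under \eqref{decay} and a lower bound on the speed at infinity. Bounded domains are treated in \cite{hn2,wz}.

Theorems~\ref{th4} and~\ref{th5} do not contain the exterior results of \cite{hn2,cfz}, which need neither an upper bound on $|v|$ nor a sign condition. We do not know whether the sign condition in \eqref{V} can be removed. Nor do we know whether boundedness can be relaxed to $|v|=o(|x|)$, which would be optimal in view of the elliptical flow.

\subsection{A convexity and decay result for the isobars}

All five theorems rest on one proposition. Its hypotheses are the following.
\begin{itemize}
\item[(H1)] The set $K\subset\R^2$ is nonempty, compact and connected, and $\Omega=\R^2\setminus K$ is connected. The flow $v$ is bounded and has no stagnation point in $\Omega$. Its streamlines in $\Omega$ are closed and run counterclockwise, and $\omega$ has one sign outside some disk.
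\item[(H2)] The pressure is continuous in $\overline\Omega$, and $p_0:=\max_{\partial\Omega}p<p_\infty:=\sup_\Omega p\le\infty$.
\item[(H3)] There is no force: $\int_{C_R}\big((v\cdot e_r)v+p\,e_r\big)=0$ for large $R$.
\end{itemize}
Define the angle $\theta:\Omega\to\T$ by $\nabla u=|v|(\cos\theta,\sin\theta)$. For a function $f$ on $\T$, let $\av f$ be its mean, $f_k$ its Fourier coefficients, and $\tilde f=f-\av f$.

\begin{pro}\label{key}
Assume {\rm(H1)--(H3)}.
\begin{itemize}
\item[\rm(i)] The map $(p,\theta)$ is a $C^2$ diffeomorphism from $\{x\in\Omega:p(x)>p_0\}$ onto $(p_0,p_\infty)\times\T$.
\item[\rm(ii)] In these coordinates there is a function $\rho$, unique up to adding a function of $p$, such that $\partial_\theta\rho=|v|\,\partial_\theta u$. It satisfies $\rho_{\pm1}=0$, and
\begin{equation}\label{defdelta}
\delta(p)=\Big(\sum_{|k|\ge2}\frac{|\rho_k(p)|^2}{k^2-1}\Big)^{1/2}
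\end{equation}
is a convex function of $p$.
\item[\rm(iii)] One has $\liminf_{p\to p_\infty}\av{\tilde\rho^2}=0$. In particular $\liminf_{p\to p_\infty}\delta(p)=0$.
\end{itemize}
\end{pro}

Since $\rho_{\pm1}=0$, the function $\rho(p,\cdot)$ is, after adding a constant, the radius of curvature of a closed convex curve. The isoperimetric deficit of that curve is $4\pi^2\delta^2$. So the absence of force is exactly what closes the curve, and no convexity of the streamlines or of the isobars is needed. Part (iii) is the core of the paper.

Several ingredients come from earlier work. The pressure is a classical independent variable in gas dynamics \cite{m}. The relation \eqref{CR} below between $p$ and $\theta$ was used for rigidity in \cite{gxx,glxx}; the second paper also integrates $\theta$ along isobars and uses the bounded mean oscillation of the pressure. Section~\ref{sec41} adapts the isoperimetric argument of Lions \cite{l}, which is also behind \cite{fwxz}. Section~\ref{sec5} borrows from Green and Osher \cite{go} the idea of comparing a radius of curvature with a root of the Steiner polynomial. As far as we know, the function $\delta$, its convexity, and the monotone quantity \eqref{defL} are new.

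\subsubsection*{Organization of the paper}

Section~\ref{sec2} sets up the coordinates and proves parts (i) and (ii) of Proposition~\ref{key}. Theorems~\ref{th3}--\ref{th5} are deduced from the proposition in Section~\ref{sec3}, and Theorems~\ref{th1} and~\ref{th2} in Section~\ref{sec4}. Part (iii) is proved in Section~\ref{sec5}, which depends only on Section~\ref{sec2}.

\section{Some common preliminaries}\label{sec2}

The pressure and the Bernoulli function $\B=p+|v|^2/2$ are of class $C^2$, and \eqref{euler} reads
\begin{equation}\label{bern}
\nabla\B=\omega\nabla u.
\end{equation}
Where $v\ne0$, set $\sigma=|v|^2$, $n=(\cos\theta,\sin\theta)$ and $\tau=n^\perp$, so that $v=|v|\tau$. Incompressibility gives $\partial_\tau|v|=|v|\partial_n\theta$. Hence $\nabla p=\sigma\big((\partial_\tau\theta)n-(\partial_n\theta)\tau\big)$, that is,
\begin{equation}\label{CR}
\nabla^\perp p=\sigma\nabla\theta.
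\end{equation}
Therefore
\begin{equation}\label{ell}
\dv(\sigma^{-1}\nabla p)=0\quad\hbox{and}\quad\dv(\sigma\nabla\theta)=0.
\end{equation}
In particular $p$ obeys the strong maximum and minimum principles away from stagnation points. We also recall that a streamline which stays in a compact set free of stagnation points is closed, because it lies in a regular part of a level set of $u$.

\subsection{Streamlines and isobars}

Assume (H1). Every streamline in $\Omega$ surrounds $K$, since otherwise $u$ would have a critical point inside it. The streamlines are thus nested, and $u$ increases strictly from the inner ones to the outer ones. It follows that $u(\Omega)$ is an open interval $(u_0,u_\infty)$, that each level set $\gamma_t=\{x\in\Omega:u(x)=t\}$ is a single streamline, and that $u\to u_\infty$ at infinity. By \eqref{bern}, there is $F\in C^2((u_0,u_\infty))$ such that
\begin{equation}\label{defF}
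\sigma=2(F(u)-p)\quad\hbox{and}\quad\omega=F'(u)\quad\hbox{in }\Omega.
\end{equation}
The function $F$ is monotone near $u_\infty$, so it has a limit $F_\infty\in[-\infty,\infty]$ there.

The angle $\theta$ increases by $2\pi$ along a streamline. By \eqref{CR} and \eqref{ell}, every $C^1$ Jordan curve $\Gamma\subset\Omega$ surrounding $K$, with outer normal $N$, satisfies
\begin{equation}\label{flux}
\int_\Gamma\sigma^{-1}\partial_Np=2\pi.
\end{equation}

\begin{lem}\label{limp}
Under {\rm(H1)}, $p(x)\to F_\infty$ as $|x|\to\infty$.
\end{lem}

\begin{proof}
If $F_\infty$ is infinite, this follows from \eqref{defF} and the boundedness of $\sigma$. Otherwise $q=F_\infty-p$ satisfies $q=\sigma/2+o(1)$ at infinity. So $q$ is bounded there, and $\liminf q\ge0$.

Fix $\varepsilon>0$. Outside a large disk, $\sigma\ge\varepsilon$ on $\{q>\varepsilon\}$. Test \eqref{ell} with $\chi^2(q-\varepsilon)_+$, where $\chi$ runs through cut-off functions of larger and larger annuli with bounded Dirichlet integrals. This shows that $\nabla(q-\varepsilon)_+$ is square integrable near infinity. Hence there are radii $R_j\to\infty$ with
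$$\int_{C_{R_j}\cap\{q>\varepsilon\}}|\nabla q|\to0.$$
By \eqref{flux}, the circle $C_{R_j}$ is not contained in $\{q>\varepsilon\}$ when $j$ is large. Thus $\max_{C_{R_j}}q\le\varepsilon+o(1)$. The maximum principle between these circles gives $\limsup q\le\varepsilon$.
\end{proof}

We shall use the theorem of Hartman and Wintner \cite{hw} in the following form. If a nonconstant $C^2$ function in a planar domain locally satisfies $|\Delta p|\le C|\nabla p|$, then the zeros of $\nabla p$ are isolated and have negative index. By \eqref{ell} and \eqref{flux}, this applies to the pressure in $\Omega$.

\begin{proof}[Proof of Proposition~\ref{key}\,{\rm(i)}]
By (H2), Lemma~\ref{limp} and the strong maximum principle,
\begin{equation}\label{pinf}
p<p_\infty\ \hbox{ in }\overline\Omega\quad\hbox{and}\quad\lim_{|x|\to\infty}p(x)=p_\infty=F_\infty.
\end{equation}
Let $c\in(p_0,p_\infty)$ be a regular value of $p$; almost every $c$ is, by Sard's theorem. Then $\Gamma_c=\{x\in\Omega:p(x)=c\}$ is a finite union of Jordan curves. By the maximum principle each of them surrounds $K$, and there is only one. The field $\nabla p$ points outward along it.

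Between two such curves the indices of the zeros of $\nabla p$ add up to $0$, so there is no zero. Hence every $c\in(p_0,p_\infty)$ is a regular value. By \eqref{CR} and \eqref{flux}, $\theta$ has a positive derivative along $\Gamma_c$ and increases by exactly $2\pi$.
\end{proof}

We set
$$u_-(c)=\min_{\Gamma_c}u,\qquad u_+(c)=\max_{\Gamma_c}u,\qquad\sigma_+(c)=\max_{\Gamma_c}\sigma.$$
By \eqref{pinf}, $\Gamma_c$ leaves every compact set as $c\to p_\infty$. In particular $u_-(c)\to u_\infty$.

\subsection{The Euler equations in the coordinates $(p,\theta)$}

We now regard $x$ and $u$ as functions of $(p,\theta)$. Put $t_*(p)=u(p,0)$ and
\begin{equation}\label{defS}
V(t,p)=\sqrt{2(F(t)-p)},\qquad S(t,p)=\int_{t_*(p)}^tV(t',p)\,dt'.
\end{equation}
The function $S$ is defined and $C^2$ on the open set of pairs $(t,p)$ such that $F>p$ on the closed interval between $t_*(p)$ and $t$. This includes all $t\in[u_-(p),u_+(p)]$, because for such $t$ the number $V(t,p)$ is the speed at some point of $\Gamma_p$. We have
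\begin{equation}\label{derS}
\partial_tS=V,\qquad\partial_tS_p=-V^{-1},\qquad\partial_tS_{pp}=-V^{-3}.
\end{equation}
Define four functions of $(p,\theta)$:
\begin{equation}\label{four}
\rho=S(u,p),\qquad\eta=x\cdot n+S_p(u,p),\qquad\ell=x\cdot\tau,\qquad G=S_{pp}(u,p).
\end{equation}

\begin{lem}\label{lemsys}
These functions satisfy
\begin{equation}\label{sys}
\partial_\theta\eta=\ell,\qquad\partial_p\eta=G,\qquad\partial_p\rho=\eta+\partial_\theta\ell.
\end{equation}
If $\rho$ does not depend on $\theta$, then the curves $\Gamma_c$ are concentric circles and are streamlines.
\end{lem}

\begin{proof}
Write $\partial_\theta x=y_1n+y_2\tau$. By \eqref{CR}, $\partial_\theta x=\sigma(\partial_px)^\perp$. Hence
$$\partial_px=\frac{y_2n-y_1\tau}{\sigma},\qquad\partial_\theta u=Vy_1,\qquad\partial_pu=\frac{y_2}V,$$
where $V=V(u,p)=|v|$. Now \eqref{derS} gives
$$\partial_\theta\eta=y_1+\ell-y_1,\qquad\partial_p\eta=\frac{y_2}\sigma-\frac{y_2}\sigma+G,\qquad\partial_p\rho=y_2+S_p,\qquad\partial_\theta\ell=y_2-x\cdot n.$$
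This proves \eqref{sys}.

If $\partial_\theta\rho\equiv0$, then $u$ depends only on $p$. So $y_1=0$ and $y_2=y_2(p)$, whence $x=x_0(p)+y_2(p)n$. Since $\partial_px\cdot\tau=0$ for every $\theta$, the point $x_0$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}\,{\rm(ii)}]
The function $\rho$ in \eqref{four} satisfies $\partial_\theta\rho=|v|\partial_\theta u$. Along $\Gamma_c$, the derivative of $u$ with respect to counterclockwise arc length is $-v\cdot N$. Thus
$$\int_\T\partial_\theta\rho\,\tau\,d\theta=-\int_{\Gamma_c}(v\cdot N)v=-\int_{\Gamma_c}\big((v\cdot N)v+pN\big)=0$$
by \eqref{euler} and (H3). Hence $\rho_{\pm1}=0$.

Let primes denote derivatives in $p$. By \eqref{sys}, $\rho_k'=(1-k^2)\eta_k$ and $\eta_k'=G_k$. Therefore
\begin{equation}\label{second}
\av\rho''=\av G,\qquad\tfrac12(\delta^2)'=-\av{\tilde\rho\,\eta},\qquad\tfrac12(\delta^2)''=\sum_{|k|\ge2}(k^2-1)|\eta_k|^2-\av{\tilde\rho\,G}.
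\end{equation}
Where $\delta>0$, the last sum is at least $(\delta')^2$ by the Cauchy--Schwarz inequality, so that
\begin{equation}\label{convex}
\delta\delta''\ge-\av{\tilde\rho\,G}.
\end{equation}
By \eqref{derS}, on each isobar $G$ is a decreasing function of $\rho$, with derivative $-V^{-4}\le-\sigma_+^{-2}$. Hence
\begin{equation}\label{cov}
-\av{\tilde\rho\,G}\ge\sigma_+^{-2}\av{\tilde\rho^2}\ge0.
\end{equation}
So the continuous nonnegative function $\delta$ is convex on each component of $\{\delta>0\}$, and therefore convex.
\end{proof}

\section{Proof of Theorems~\ref{th3}--\ref{th5}}\label{sec3}

In Theorems~\ref{th4} and~\ref{th5}, let $K$ be the closed obstacle. In Theorem~\ref{th3}, let $K$ be the stagnation set. It is compact and connected, and it is nonempty because there are closed streamlines. Both $\nabla u$ and $\nabla p$ vanish on it, so $u$ and $p$ are constant on $K$ by Sard's theorem. Its complement is connected, since a bounded component would contain a critical point of $u$.

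In all three cases, $u$ is constant on the boundary of $\Omega=\R^2\setminus K$ and has no critical point in $\Omega$. Between $\partial\Omega$ and a distant closed streamline, $u$ therefore lies strictly between its two boundary values. So every streamline stays in a compact subset of $\Omega$ and is closed. The streamlines are nested, and $u$ is strictly monotone across them. After changing $v$ into $-v$ if necessary, (H1) holds.

\subsection{Constant boundary pressure: proof of Theorems~\ref{th3} and~\ref{th5}}

In Theorem~\ref{th5}, $\B$ is constant on $\partial\Omega$ by \eqref{bern}. So in both theorems $p$ equals a constant $p_0$ on $\partial\Omega$. Condition (H3) follows from the divergence theorem, applied in $B_R$ for Theorem~\ref{th3} and in $B_R\cap\Omega$ for Theorem~\ref{th5}.

We claim that $F_\infty>p_0$, which gives (H2) by Lemma~\ref{limp}. If $F_\infty=p_0$, then $p$ is constant by the maximum principle, contrary to \eqref{flux}. If $F_\infty<p_0$, choose a regular value $c\in(F_\infty,p_0)$. Then $K\cup\{p>c\}$ is a bounded neighborhood of $K$, and the outward flux of $\sigma^{-1}\nabla p$ through its boundary is negative. By \eqref{ell} and \eqref{flux} this flux equals $2\pi$. The claim follows.

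By the strong minimum principle, $p>p_0$ in $\Omega$. Hence the curves $\Gamma_c$ fill $\Omega$ and approach $\partial\Omega$ as $c\to p_0$. It follows that
$$\osc_\theta\rho(c,\cdot)\le\|v\|_\infty\big(u_+(c)-u_-(c)\big)\to0\quad\hbox{as }c\to p_0.$$
Thus the nonnegative convex function $\delta$ tends to $0$ at $p_0$. By Proposition~\ref{key}\,(iii), it vanishes identically. Since $\rho_{\pm1}=0$, the function $\rho$ does not depend on $\theta$. By Lemma~\ref{lemsys}, $\Omega$ is a union of concentric circular streamlines, and $K$ is a point or a closed disk with the same center. \qed

\subsection{The exterior of a disk: proof of Theorem~\ref{th4}}

A circular flow has constant pressure on $C_a$, so it exerts no force. Conversely, assume that $\int_{C_a}p\,e_r=0$. Then (H3) holds. On $C_a$, the angle $\theta$ is the polar angle, and $e_r\cdot\nabla p=\sigma/a>0$ by \eqref{CR}. This gives (H2). Let $P(\theta)=p(a\cos\theta,a\sin\theta)$, so that $p_0=\max P$. We shall extend $\delta$ to a convex function on $(-\infty,p_\infty)$.

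Since $\nabla p$ points outward on $C_a$ and on each $\Gamma_c$, the index argument of Section~\ref{sec2} shows that $\nabla p\ne0$ in $\overline\Omega$. Every trajectory of $\nabla p$ then runs from $C_a$ to infinity, and $\theta$ is constant along it. So $(p,\theta)$ is a diffeomorphism from $\overline\Omega$ onto $\{P(\theta)\le p<p_\infty\}$.

If $P(\theta)\le p\le p_0$, the point with coordinates $(p,\theta)$ is joined to $C_a$ by an arc of isobar. Hence $F>p$ on $[u_0,u(p,\theta)]$, where $u_0$ is the value of $u$ on $C_a$. By compactness this remains true for $p<p_0+\varepsilon$, for some $\varepsilon>0$. In that range we may use $t_*\equiv u_0$ in \eqref{defS}. This does not change $\delta$ on $(p_0,p_0+\varepsilon)$, and \eqref{sys} still holds.

On the graph $p=P(\theta)$ we then have $\rho=\ell=G=0$ and $\eta=a$. Below the graph we set
$$\rho=a\,(p-P(\theta)),\qquad\eta=a,\qquad\ell=0,\qquad G=0.$$
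The extended functions are locally Lipschitz on $(-\infty,p_0+\varepsilon)\times\T$ and solve \eqref{sys} almost everywhere. In particular $\rho_{\pm1}$ does not depend on $p$, and it vanishes because $P_{\pm1}=0$. For each $p$, the function $G$ is still a nonincreasing function of $\rho$. So $\delta^2$ is locally $C^{1,1}$, and \eqref{convex} holds almost everywhere on $\{\delta>0\}$ with a nonnegative right-hand side.

Thus $\delta$ is convex on $(-\infty,p_\infty)$. It is constant for $p\le\min P$, hence nondecreasing. By Proposition~\ref{key}\,(iii), $\delta\equiv0$. Then $P$ is constant, the curves $\Gamma_c$ fill $\Omega$, and $v$ is circular by Lemma~\ref{lemsys}. \qed

\section{Proof of Theorems~\ref{th1} and~\ref{th2}}\label{sec4}

In this section we may assume that $\omega\ge0$ in $\R^2$.

\subsection{Closed streamlines at infinity: proof of Theorem~\ref{th2}}\label{sec41}

Let $\Omega$ be the exterior of the closed streamline $\gamma$. Closed streamlines run counterclockwise by Stokes' theorem, so (H1) holds. The function $F$ is nondecreasing, so $p<\B\le F_\infty$ on $\gamma$. With Lemma~\ref{limp} this gives (H2). Finally, (H3) holds because $v$ is defined in the whole plane.

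We shall prove that the stagnation set is connected, and then apply Theorem~\ref{th3}. For $c\in(p_0,p_\infty)$, let $D_c$ be the domain enclosed by $\Gamma_c$, let $A(c)$ be its area, and let $L(c)$ be the length of $\Gamma_c$. Put
$$I(c)=\int_{D_c}(\B-c).$$

\medskip\noindent\emph{Step 1. We have}
\begin{equation}\label{step1}
I\le0\quad\hbox{and}\quad\liminf_{c\to p_\infty}\sigma_+(c)\big(L(c)^2-4\pi A(c)\big)=0.
\end{equation}
By \eqref{euler}, $\dv\big((x\cdot v)v+(p-c)x\big)=2(\B-c)$. Together with \eqref{sys} and \eqref{second}, this gives
\begin{equation}\label{virial}
\big(\delta^2+\av{\tilde\rho^2}\big)'=-2\av{\ell\,\partial_\theta\rho}=\frac1\pi\int_{\Gamma_c}(x\cdot v)(v\cdot N)=\frac2\pi I(c).
\end{equation}
The coarea formula, \eqref{flux}, and the Cauchy--Schwarz and isoperimetric inequalities give
$$I'(c)=\frac12\int_{\Gamma_c}\frac\sigma{|\nabla p|}-A\ge\frac{L^2}{4\pi}-A\ge0.$$
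If $I$ were positive somewhere, it would stay positive. By \eqref{virial}, the nonnegative function $\delta^2+\av{\tilde\rho^2}$ would then be strictly increasing near $p_\infty$. Since it is at most $\frac43\av{\tilde\rho^2}$, this contradicts Proposition~\ref{key}\,(iii).

Hence $I\le0$, and $L^2-4\pi A$ is integrable near $p_\infty$. To obtain \eqref{step1}, it remains to note that
\begin{equation}\label{diverge}
\int^{p_\infty}\frac{dc}{\sigma_+(c)}=\infty.
\end{equation}
Indeed, $\sigma_+$ is bounded, and if $p_\infty<\infty$ then $\sigma_+(c)\le2(p_\infty-c)$ by \eqref{defF} and \eqref{pinf}.

\medskip\noindent\emph{Step 2. For almost every $h<p_\infty$, the set $\{\B<h\}$ is empty or is a disk, and $|v|$ is constant on its boundary.}

Fix $c$. For $h\in\R$, let $O_h=D_c\cap\{\B<h\}$ and
$$Q(h)=\int_{O_h}\omega+\int_{\Gamma_c\cap\{\B<h\}}\Big(\sqrt{2(h-c)}-v\cdot N^\perp\Big).$$
Both integrands are nonnegative, so $Q$ is nonnegative and nondecreasing. Almost every $h$ is a regular value of $\B$ and of $\B|_{\Gamma_c}$. For such $h$, put $\psi=\sqrt{2(h-p)}$ on $\partial O_h$. On the part of $\partial O_h$ where $\B=h$, the outer normal is $n$ by \eqref{bern}, and $\psi=|v|=|\nabla\B|/\omega$. By Stokes' theorem and the coarea formula,
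$$Q(h)=\int_{\partial O_h}\psi\quad\hbox{and}\quad Q'(h)\ge\int_{\partial O_h}\frac1\psi\quad\hbox{for almost every }h.$$
In the second inequality we have dropped the nonnegative contribution of the growth of $\Gamma_c\cap\{\B<h\}$. Set
$$\mathcal D(h)=\int_{\partial O_h}\psi\int_{\partial O_h}\frac1\psi-4\pi|O_h|.$$
By the Cauchy--Schwarz and isoperimetric inequalities, $\mathcal D\ge0$.

Let $h_c=c+\sigma_+(c)/2$. Then $\B\le h_c$ in $D_c$. Otherwise, for some regular value $h>h_c$, the nonempty set $D_c\cap\{\B>h\}$ would have outer normal $-n$, and the integral of $\omega$ over it would be negative. Hence $Q(h)=\sqrt{2(h-c)}\,L$ for $h>h_c$, and
$$\int_{-\infty}^{h_c}QQ'\,dh\le\frac{\sigma_+L^2}2,\qquad\int_{-\infty}^{h_c}|O_h|\,dh=\int_{D_c}(h_c-\B)=\frac{\sigma_+A}2-I.$$
Therefore
\begin{equation}\label{lions}
\int_{-\infty}^{h_c}\mathcal D(h)\,dh\le\frac{\sigma_+}2\big(L^2-4\pi A\big)+4\pi I.
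\end{equation}

Now fix $h_1<p_\infty$. The set $\{\B\le h_1\}$ is bounded. For $c$ close to $p_\infty$ it lies in $D_c$, and $h_c>h_1$, so $\mathcal D$ does not depend on $c$ on $(-\infty,h_1)$. By \eqref{step1} and \eqref{lions}, $\mathcal D=0$ almost everywhere on that interval. The equality cases of the two inequalities complete Step~2.

\medskip\noindent\emph{Step 3. The stagnation set is $Z=\{\B=\min\B\}$, and it is connected.}

We have $\B\le p_\infty$ in $\R^2$, because $h_c=\max_{\Gamma_c}\B\le F_\infty$. Also $\B\to p_\infty$ at infinity. By \eqref{bern}, $\omega=0$ on any open set where $\B$ is constant. Since the circulation along $\gamma$ is positive, $\B$ is not constant, and it attains its minimum.

The disks of Step~2 which correspond to regular values of $\B$ are bounded by streamlines. So each of them carries positive total vorticity and contains a stagnation point. The set $Z$ is a decreasing intersection of their closures. It is therefore either a stagnation point, or a closed disk in which $u$ is harmonic with constant boundary values. In both cases $v=0$ on $Z$.

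Let now $h=\B(x_*)>\min\B$. The set $D^-=\{\B<h\}$ is an increasing union of disks from Step~2. It is bounded. This is clear if $h<p_\infty$. If $h=p_\infty$ and $D^-$ were unbounded, the monotonicity of $F$ would give $\Omega\subset D^-$, and convexity would give $D^-=\R^2$, although $x_*\notin D^-$. So $D^-$ is a disk, with center $x_0$ say. On its boundary $u$ and $|v|$ are constant, and $|v|>0$ because $\int_{D^-}\omega>0$.

The set $D^+=\{\B\le h\}$ is a closed disk or the plane, and $x_*\in D^+\setminus D^-$. If $D^+=\overline{D^-}$, then $v(x_*)\ne0$. Otherwise $u$ is harmonic in the connected open set $\operatorname{int}D^+\setminus\overline{D^-}$. By uniqueness for the Cauchy problem, $u=c_1\ln|x-x_0|+c_2$ there, with $c_1\ne0$. Again $v(x_*)\ne0$.

This proves Step~3, and $v$ is circular by Theorem~\ref{th3}. \qed

\subsection{The dichotomy: proof of Theorem~\ref{th1}}

Let $0<m\le\sigma\le M$ outside $B_{R_0}$, so that the equations \eqref{ell} are uniformly elliptic there. We have $\nabla p=-\dv(v\otimes v)$. By the Ne\v cas inequality, which is scale invariant on disks,
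$$\min_{c\in\R}\|p-c\|_{L^2(B_{4R})}\le C\|v\otimes v\|_{L^2(B_{4R})}\le CR.$$
The interior $L^2$--$L^\infty$ estimate \cite[Theorem~8.17]{gt} then shows that $\osc_{C_R}p$ stays bounded as $R\to\infty$.

\subsubsection*{The case of unbounded pressure}

In this case $p$ tends uniformly to $+\infty$, or to $-\infty$, on a sequence of circles $C_{R_j}$. By the maximum principle between these circles, $|p|\to\infty$ at infinity. Hence $|\B|\to\infty$. Since $\B$ is constant along streamlines, the streamline through a point $x$ with $|x|$ large is bounded, avoids $B_{R_0}$, and is closed. It encloses a stagnation point, and it avoids any given disk when $|x|$ is large enough. So $v$ has closed streamlines at infinity, and it is circular by Theorem~\ref{th2}.

\subsubsection*{The case of bounded pressure}

Caccioppoli's inequality shows that $\nabla p$, and hence $\nabla\theta$, is square integrable near infinity. So $\theta$ has degree zero on large circles and can be taken real valued there. Let
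$$E(R)=\int_{|x|>R}\sigma|\nabla\theta|^2.$$
By \eqref{CR}, $\int_{C_R}\sigma\partial_r\theta=0$. Integrate by parts between $C_R$ and circles $C_{R_j}$ with $R_j\int_{C_{R_j}}|\nabla\theta|^2\to0$. This gives $E(R)=-\int_{C_R}\sigma(\theta-c)\partial_r\theta$ for every constant $c$. As in \cite{ps}, it follows that
\begin{equation}\label{wirt}
2\sqrt{\lambda_R}\,E(R)\le-RE'(R),
\end{equation}
where $\lambda_R$ is the first positive eigenvalue of $-(\sigma_Rf')'=\lambda\sigma_Rf$ on $\T$, with $\sigma_R(\varphi)=\sigma(R\cos\varphi,R\sin\varphi)$.

Since $\lambda_R\ge m/M$, the function $E$ decays like a negative power of $R$. By Poincar\'e's inequality and the interior estimate, the oscillations of $p$ and $\theta$ on $\{2R\le|x|\le4R\}$ are at most $CE(R)^{1/2}$. So $p$ and $\theta$ have finite limits at infinity. After a rotation and a normalization of the pressure, $p\to0$ and $n\to e_2=(0,1)$.

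We next improve the rate. Call a vector $e$ upward if $e\cdot e_2>0$. For such $e$, \eqref{bern} gives $e\cdot\nabla\B\ge0$ outside some disk. So the bounded function $\B(re)$ has a limit as $r\to\infty$. If $e$ and $e'$ are upward, then so is $ke'-e$ for large $k$, and $\B(rke')\ge\B(re)$ for large $r$. Hence the limit is the same for all upward vectors. The same holds for downward vectors.

As $\sigma=2\B+o(1)$, the weights $\sigma_R$ converge boundedly almost everywhere to a weight which equals a constant $\sigma_1>0$ on $(0,\pi)$ and a constant $\sigma_2>0$ on $(-\pi,0)$. If $f$ is an eigenfunction for this weight, then $\sigma_1f(\varphi)+\sigma_2f(-\varphi)$ and $f(\varphi)-f(-\varphi)$ solve the Neumann and Dirichlet problems for $-d^2/d\varphi^2$ on $(0,\pi)$, with the same eigenvalue. They are not both zero, so positive eigenvalues are at least $1$. By weak compactness in $H^1(\T)$ and lower semicontinuity of the Rayleigh quotient, $\liminf\lambda_R\ge1$. Now \eqref{wirt} gives $E(R)=O(R^{-3/2})$, and
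\begin{equation}\label{rate}
|p|+|n-e_2|=O(|x|^{-3/4}).
\end{equation}

Finally, put $W=\sqrt{2\max(\B,m/4)}$ and consider the locally Lipschitz field
$$X=W\nabla u-W^2e_2+v_2v+p\,e_2.$$
By \eqref{euler}, $\dv(v_2v+p\,e_2)=0$. Hence, by \eqref{bern}, almost everywhere
$$\dv X=\begin{cases}\omega\,|\nabla u-We_2|^2/W&\hbox{in }\{\B>m/4\},\\ \omega\,W&\hbox{in }\{\B\le m/4\}.\end{cases}$$
Near infinity $\B>m/4$, so $p=(W^2-|\nabla u|^2)/2$ and
$$X=\Big(\partial_1u\,(W-\partial_2u),\ \tfrac12(\partial_1u)^2-\tfrac12(W-\partial_2u)^2\Big).$$
By \eqref{rate}, $|X|=\frac12|\nabla u-We_2|^2=O(|x|^{-3/2})$. The flux of $X$ through $C_R$ thus tends to $0$, and the nonnegative function $\dv X$ vanishes almost everywhere. In particular $\partial_1u=0$ in the open set $\{\omega>0\}$.

So $\partial_1u$ is harmonic in the open set where it is nonzero. It tends to $0$ at infinity, hence it vanishes identically by the maximum principle. The flow is parallel. \qed

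\section{Proof of Proposition~\ref{key}\,(iii)}\label{sec5}

We first prove two inequalities for functions on the circle. We then treat separately the two possible signs of the vorticity near infinity.

\subsection{Two inequalities on the circle}

Let $\rho\in C(\T)$ satisfy $\rho_{\pm1}=0$ and $\delta>0$, with $\delta$ as in \eqref{defdelta}. Put
\begin{equation}\label{defxi}
\xi=1+\tilde\rho/\delta,\qquad\hbox{so that }\av\xi=1.
\end{equation}
The pointwise bounds in the next lemma are a form of Bonnesen's inequality for the minimal annulus \cite{b}.

\begin{lem}\label{lemg}
There is $g\in C(\T)$ such that
$$0\le g\le2,\qquad\av g=1,\qquad\av{(g-1)^2}\le\tfrac13,\qquad\av{\xi g}=0.$$
In particular, $\min\xi\le0$.
\end{lem}

\begin{proof}
The equation $-\phi''-\phi=\tilde\rho/\delta$ has $C^2$ solutions on $\T$, which differ by first harmonics. Each of them satisfies
$$\av\phi=0\quad\hbox{and}\quad\av{\phi'^2-\phi^2}=\av{\xi\phi}=1.$$
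Choose one with the least oscillation. By Chebyshev's alternation theorem for trigonometric polynomials of degree one, $\phi$ attains its maximum and its minimum alternately at four points. So it takes every intermediate value at least four times.

Let $\phi^*$ be the even, $\pi$-periodic function which is nonincreasing on $[0,\pi/2]$ and equimeasurable with $\phi$. It takes almost every intermediate value exactly four times. The P\'olya--Szeg\H o argument, that is, the coarea formula and the Cauchy--Schwarz inequality on each level, gives $\av{(\phi^*)'^2}\le\av{\phi'^2}$. Writing $\phi^*=\sum_{j\ge1}c_j\cos2j\theta$, we get $\sum(4j^2-1)c_j^2\le2$. Hence
$$\av{\phi^2}=\frac12\sum_{j\ge1}c_j^2\le\frac13\quad\hbox{and}\quad\|\phi\|_\infty^2\le2\sum_{j\ge1}\frac1{4j^2-1}=1.$$
Take $g=1-\phi$.
\end{proof}

On the interval $[0,6]$ we use the weights
$$\nu(z)=1-\frac z6\quad\hbox{and}\quad w=-(\nu^3)'=\frac{\nu^2}2.$$
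They satisfy
\begin{equation}\label{weights}
\int_0^6w\,dz=1,\qquad\int_0^6zw\,dz=\frac32,\qquad zw+3\nu^3=6w.
\end{equation}

\begin{lem}\label{lemH}
Let $s$ be continuous, positive and nonincreasing on $[\min\xi,\infty)$. Put
\begin{equation}\label{defab}
H(z)=\int_0^zs^2,\qquad\alpha=\int_0^6ws\,dz,\qquad\beta=\int_0^6zws\,dz.
\end{equation}
Then
$$\av{(\xi-1)H(\xi)}\ge\frac{15}7\alpha^2\quad\hbox{and}\quad\av{\xi H(\xi)}\ge\int_0^6wH\,dz+\frac{20}{27}\beta^2.$$
\end{lem}

\begin{proof}
We begin with truncations. For $k\in[0,6]$, let $\zeta=\min(\xi,k)$ and $m=\av\zeta\le1$. With $g$ from Lemma~\ref{lemg}, we have $\av{\zeta g}\le0$. This has two consequences. First, $m\le\av{(\zeta-m)(1-g)}$, so that $\av{\zeta^2}\ge4m_+^2$ by the Cauchy--Schwarz inequality. Second, $k\le\av{(k-\zeta)g}\le2(k-m)$, so that $2m\le k$. Now
$$\av{\xi\zeta}=\av{\zeta^2}+k(1-m)\ge4m_+^2+k(1-m).$$
Minimizing in $m$ gives
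\begin{equation}\label{trunc1}
\av{\xi\zeta}\ge k-\frac{k^2}{16}=\int_0^k\Big(1-\frac z8\Big)dz
\end{equation}
and
$$\av{(\xi-1)\zeta}=\av{\xi\zeta}-m\ge\frac{7k}8-\frac{k^2}{16}-\frac1{16}.$$
Using $2m\le k$ we also get $\av{\xi\zeta}\ge2m$, that is, $\av{(\xi-1)\zeta}\ge\frac12\av{\xi\zeta}$. Since $\int_0^k\nu=k-k^2/12=3(1-\nu(k)^2)$, these bounds imply
\begin{equation}\label{trunc2}
\av{(\xi-1)\zeta}\ge\max\Big(\frac12\int_0^k\nu,\ \frac78\int_0^k\nu-\frac1{16}\Big)=\int_0^k\Lambda,
\end{equation}
where $\Lambda=\nu/2$ if $\nu^2>17/18$, and $\Lambda=7\nu/8$ otherwise.

Since $s$ is nonincreasing, there is a positive measure $\mu$ on $[0,6]$ with $s(z)^2=\mu([z,6])$ for $z\in[0,6]$. Then
$$H(z)=\int\min(z,k)\,d\mu(k)+H_1(z),$$
where $H_1$ is nondecreasing and vanishes on $[0,6]$. Both $\xi H_1(\xi)$ and $(\xi-1)H_1(\xi)$ are nonnegative. Integrating \eqref{trunc1} and \eqref{trunc2} against $\mu$, we obtain
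$$\av{(\xi-1)H(\xi)}\ge\int_0^6\Lambda s^2\,dz,\qquad\av{\xi H(\xi)}\ge\int_0^6\Big(1-\frac z8\Big)s^2\,dz.$$

The first claim now follows from the Cauchy--Schwarz inequality, because
$$\int_0^6\frac{w^2}\Lambda\,dz=\frac38\Big(2\cdot\frac{35}{324}+\frac87\cdot\frac{289}{324}\Big)=\frac{467}{1008}<\frac7{15}.$$
For the second, note that $\int_0^6wH=\int_0^6\nu^3s^2$, and that
$$1-\frac z8-\nu^3=\frac{(1-\nu)(1+2\nu)^2}4\ge2\nu(1-\nu),\qquad\int_0^6\frac{(zw)^2}{2\nu(1-\nu)}\,dz=\frac{27}{20}.$$
We conclude by the Cauchy--Schwarz inequality again.
\end{proof}

\subsection{Nonnegative vorticity near infinity: the monotonicity formula}

Assume that $F$ is nondecreasing on $[t_1,u_\infty)$. The flux of $\nabla u$ through a large circle is at least $\int_{\gamma_{t_1}}|v|>0$. So the circular means of $u$ grow at least logarithmically, and $u_\infty=\infty$. Moreover $\sigma_+$ is bounded, and $\sigma_+(p)\le2(p_\infty-p)$ near $p_\infty$ if $p_\infty$ is finite. Hence
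\begin{equation}\label{diverge2}
\int^{p_\infty}\frac{dp}{\sigma_+}=\int^{p_\infty}\frac{dp}{\sigma_+^2}=\infty.
\end{equation}

It suffices to prove that $\delta$ is nonincreasing. Indeed, $(\delta^2)'$ is then nonpositive, so \eqref{second} and \eqref{cov} show that $\sigma_+^{-2}\av{\tilde\rho^2}$ is integrable near $p_\infty$. With \eqref{diverge2}, this gives (iii).

Suppose that $\delta$ is not nonincreasing. By convexity, $\delta>0$ and $\delta'>0$ on some interval $[p_1,p_\infty)$, and we may assume that $u_->t_1$ there. We work on this interval, where $\delta$ is $C^2$.

\medskip\noindent\emph{Step 1. Rescaled streamline labels.}
Let $b(p)=\av\rho-\delta$, so that $\rho=b+\delta\xi$ with $\xi$ as in \eqref{defxi}. Since $F$ is nondecreasing, $S(\cdot,p)$ is defined on $[u_-(p),\infty)$ and increases to $\infty$. For $z\ge\min\xi$, and in particular for $z\ge0$, we can therefore define $t(z,p)\ge u_-(p)$ by
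$$S(t(z,p),p)=b(p)+z\,\delta(p).$$
Note that $t(\xi,p)=u$. Put
$$r(z,p)=b'(p)-S_p(t(z,p),p),\qquad s(z,p)=\frac{\delta(p)}{V(t(z,p),p)^2}.$$
For a nearly circular flow, $r$ is close to the radius of the streamline $\gamma_t$. The function $s$ is nonincreasing in $z$, because $F$ is nondecreasing. Let $H$, $\alpha$ and $\beta$ be given by \eqref{defab}.

By \eqref{derS},
\begin{equation}\label{dert}
\partial_zt=\frac\delta V,\qquad\partial_pt=\frac{r+z\delta'}V,\qquad\partial_zr=s,\qquad S_{pp}(t(z,p),p)=G^0-\frac{H(z)}\delta,
\end{equation}
where $G^0=S_{pp}(t(0,p),p)$. In particular $G=G^0-H(\xi)/\delta$. Hence \eqref{convex} and \eqref{second} become
\begin{equation}\label{acc}
\delta\delta''\ge\av{(\xi-1)H(\xi)},\qquad\delta b''=\delta\av G-\delta\delta''\le\delta G^0-\av{\xi H(\xi)}.
\end{equation}
Since $\partial_pr=b''-S_{pp}+\partial_pt/V$, it follows that
\begin{equation}\label{burgers}
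\delta\,\partial_pr\le(r+z\delta')s+H(z)-\av{\xi H(\xi)}.
\end{equation}

At $z=0$ this gives $\delta\,\partial_pr\le rs$. So if $r(0,p)$ were negative for some $p$, it would stay negative. By \eqref{dert}, $t(0,p)$ would then decrease, whereas $t(0,p)\ge u_-(p)\to\infty$. Therefore
\begin{equation}\label{rpos}
r(0,p)\ge0.
\end{equation}

\medskip\noindent\emph{Step 2. A system of differential inequalities.}
Define the mean radius
$$U(p)=\int_0^6wr\,dz=r(0,p)+\int_0^6\nu^3s\,dz>0.$$
By \eqref{weights} and \eqref{rpos}, $6\alpha\le3U+\beta$. The functions $z$ and $r$ are increasing in $z$, while $s$ is nonincreasing. Chebyshev's inequality for the probability measure $w\,dz$ gives $\beta\le\frac32\alpha$ and $\int_0^6wrs\le\alpha U$. Thus
\begin{equation}\label{constraints}
\beta\le\tfrac32\alpha\le U,\qquad6\alpha\le3U+\beta.
\end{equation}
Integrate \eqref{burgers} against $w$, and apply Lemma~\ref{lemH} to the result and to \eqref{acc}. We obtain
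\begin{equation}\label{ode}
\delta U'\le\alpha U+\beta\delta'-\frac{20}{27}\beta^2,\qquad\delta\delta''\ge\frac{15}7\alpha^2.
\end{equation}

\medskip\noindent\emph{Step 3. The monotone quantity.}
We claim that the locally Lipschitz function
\begin{equation}\label{defL}
\mathcal L(p)=\ln\frac{\delta^2\min\big(\delta',\frac9{10}U\big)}{U^3}
\end{equation}
satisfies
\begin{equation}\label{mono}
\mathcal L'\ge\frac{\alpha}{25\,\delta}\quad\hbox{almost everywhere}.
\end{equation}
Put $j=\delta'/U$, $\hat\alpha=\alpha/U$ and $\hat\beta=\beta/U$, and let a dot denote $\frac\delta U\frac d{dp}$. The claim is that $\dot{\mathcal L}\ge\hat\alpha/25$. By \eqref{ode},
$$(\ln\delta)\dot{}=j,\qquad(\ln\delta')\dot{}\ge\frac{15\hat\alpha^2}{7j},\qquad(\ln U)\dot{}\le\hat\alpha+j\hat\beta-\frac{20}{27}\hat\beta^2\le\hat\alpha+\frac{27}{80}j^2.$$
Almost everywhere on $\{j\le9/10\}$, we have $2-\frac{81}{80}j\ge\frac{27}{25}$, and so
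$$\dot{\mathcal L}\ge2j+\frac{15\hat\alpha^2}{7j}-3\hat\alpha-\frac{81}{80}j^2\ge\frac{27}{25}j+\frac{15\hat\alpha^2}{7j}-3\hat\alpha\ge\Big(\frac{18}{\sqrt{35}}-3\Big)\hat\alpha\ge\frac{\hat\alpha}{25}.$$
On $\{j>9/10\}$ we use \eqref{constraints}, which gives $\hat\beta\le1$ and $\hat\alpha\le(3+\hat\beta)/6\le2/3$. Then
$$\dot{\mathcal L}\ge2\Big(j(1-\hat\beta)-\hat\alpha+\frac{20}{27}\hat\beta^2\Big)\ge2\Big(\frac25-\frac{16}{15}\hat\beta+\frac{20}{27}\hat\beta^2\Big)\ge\frac4{125}\ge\frac{\hat\alpha}{25}.$$
This proves \eqref{mono}.

\medskip\noindent\emph{Step 4. Conclusion.}
The interval $[0,1]$ lies in the range of $\xi$. So for $z\in[0,1]$, the number $V(t(z,p),p)$ is the speed at some point of $\Gamma_p$, and $s\ge\delta/\sigma_+$. As $\int_0^1w=91/216>2/5$, we get $\alpha\ge2\delta/(5\sigma_+)$. By \eqref{mono} and \eqref{constraints},
$$\mathcal L'\ge\frac2{125\,\sigma_+}\qquad\hbox{and}\qquad\mathcal L\le2\ln\frac\delta U\le2\ln\frac{5\sigma_+}3.$$
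By \eqref{diverge2}, the first inequality gives $\mathcal L\to\infty$ as $p\to p_\infty$. The second shows that $\mathcal L$ is bounded above, because $v$ is bounded. This contradiction proves that $\delta$ is nonincreasing.

\subsection{Nonpositive vorticity near infinity}

Assume now that $F$ is nonincreasing on $[t_1,u_\infty)$. Then $F\ge p_\infty$ on that interval, and the circulation $\int_{\gamma_t}|v|$ is at most its value $\kappa$ at $t_1$. Let $M(t)=\max_{\gamma_t}|v|$.

The vector $v$ takes all directions along $\gamma_t$, so its total variation along this curve is at least $2M(t)$. Since $|\partial_\tau v|=|\nabla p|/|v|$, the Cauchy--Schwarz inequality gives
$$4M(t)^2\le\kappa\int_{\gamma_t}\frac{|\nabla p|^2}{|v|^3}.$$
For $t$ close to $u_\infty$, the map $(p,\theta)$ is injective on $\{u>t\}$, with Jacobian $|\nabla p|^2/\sigma$. On that set the minimum principle gives
$$p\ge\min_{\gamma_t}p=F(t)-\frac{M(t)^2}2\ge p_\infty-\frac{M(t)^2}2.$$
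By the coarea formula and a change of variables,
$$4\int_t^{u_\infty}M^2\le\kappa\int_{\{u>t\}}\frac{|\nabla p|^2}\sigma\le\pi\kappa M(t)^2.$$
If $u_\infty=\infty$, this differential inequality shows that $\int_t^\infty M^2$ decays exponentially, so $M$ is integrable near $u_\infty$. If $u_\infty<\infty$, the same holds because $M$ is bounded. Therefore
$$\osc_\theta\rho(p,\cdot)=\int_{u_-(p)}^{u_+(p)}V(t,p)\,dt\le\int_{u_-(p)}^{u_\infty}M(t)\,dt\to0\quad\hbox{as }p\to p_\infty.$$
This completes the proof of Proposition~\ref{key}. \qed

\end{document}
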